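\documentclass[a4paper]{amsart}
\usepackage{amssymb, enumerate, hyperref}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{prp}[lma]{Proposition}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}
\theoremstyle{definition}
\newtheorem{dfn}[lma]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[lma]{Remark}
\newtheorem{qst}[lma]{Question}

\newcommand{\U}{\mathcal{U}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\ca}{$C^*$-algebra}
\newcommand{\stHom}{$\ast$-ho\-mo\-mor\-phism}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\her}{her}

\title{Central pureness is detected by a single element}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L05; Secondary 19K14, 46L35, 46L80.}

\begin{document}

\begin{abstract}
We prove that a separable \ca{} $A$ is $\calZ$-stable if and only if $C^*(x)'\cap A_\U$ is pure for each element $x\in A$. It is enough that, for a nonmeagre set of $x$, the corrected relative commutant has no characters. For nonseparable algebras, the same conditions characterize separable $\calZ$-stability.

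Normal elements do not suffice: in a pure \ca, every separable type~I subalgebra has a pure relative commutant. We deduce that every nonzero, unital, pure \ca{} contains a unital copy of $\calZ$.
\end{abstract}

\maketitle

\section{Introduction}

A \ca{} is \emph{$\calZ$-stable} if it tensorially absorbs the Jiang--Su algebra $\calZ$, and \emph{pure} if its Cuntz semigroup is almost unperforated and almost divisible \cite{Win12}. The first property implies the second. For separable, simple, nuclear \ca s, the converse is part of the Toms--Winter conjecture and was recently proved in \cite{OAIb, EHS}; the first of these papers also treats nonsimple algebras. Without nuclearity the converse fails, since reduced free group \ca s are pure \cite{AGKP} but not $\calZ$-stable.

Perera, Thiel and Vilalta \cite{PTV} showed that the gap closes on passing to central sequences. Let $\U$ be a free ultrafilter on $\mathbb N$, and for a separable subalgebra $B$ of the ultrapower $A_\U$ set
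\[
F(B,A):=(B'\cap A_\U)/(B^\perp\cap A_\U).
\]
Their main theorem says that a separable \ca{} $A$ is $\calZ$-stable exactly when $A'\cap A_\U$, or equivalently $F(A):=F(A,A)$, is pure. They also characterize separable $\calZ$-stability by pureness of $F(B,A)$ for all separable $B\subseteq A_\U$. Since then, OpenAI \cite{OAIa} has answered a question of Kirchberg and R{\o}rdam \cite{KR15} by showing that a unital, separable \ca{} $A$ is $\calZ$-stable as soon as $F(A)$ has no characters.

These criteria ask for sequences that commute with arbitrarily many elements at once. We show that one element at a time is enough. Write $F(x,A)$ for $F(C^*(x),A)$.

\begin{thmIntro}[see \ref{thm:Main}]\label{A}
For a \ca{} $A$, the following are equivalent:
\begin{enumerate}[{\rm (1)}]
\item $A$ is separably $\calZ$-stable (for separable $A$, this means $\calZ$-stable).
\item $C^*(x)'\cap A_\U$ is pure for every $x\in A$.
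\item The set of $x\in A$ for which $F(x,A)$ is pure is somewhere dense.
\item The set of $x\in A$ for which $F(x,A)$ has no characters is nonmeagre.
\end{enumerate}
\end{thmIntro}

Thus, if a separable \ca{} $A$ is not $\calZ$-stable, then a generic element witnesses this: $F(x,A)$ has a character for a dense $G_\delta$-set of $x$. Since $F(A)$ maps unitally to every $F(x,A)$, Theorem~\ref{A} strengthens both characterizations in \cite{PTV} and the character criterion of \cite{OAIa}. We do not assume that $A$ is finitely generated, let alone that its generic element is a generator. The criterion of \cite{OAIa} is used only for the implication `(4)$\Rightarrow$(1)'. Theorem~\ref{thm:D} is a version for any strongly self-absorbing \ca.

Theorem~\ref{A} is sharp in two respects. In~(4), `nonmeagre' cannot be replaced by `dense' (Remark~\ref{rmk:Dense}). Further, an element is a pair of self-adjoint elements, and one self-adjoint element does not suffice. Indeed, the next result applies to reduced free group \ca s.

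\begin{thmIntro}[see \ref{thm:TypeI}]\label{B}
Let $A$ be a pure \ca, and let $N\subseteq A_\U$ be a separable subalgebra that is locally approximated by type~I subalgebras. Then $N'\cap A_\U$ is pure. In particular, $C^*(x)'\cap A_\U$ is pure for every normal $x\in A$.
\end{thmIntro}

This leads to a positive answer to \cite[Question~3.4]{PTV}. The case of stable rank one is \cite[Proposition~7.6.5]{APT}.

\begin{thmIntro}[see \ref{thm:Embed}]\label{C}
Every nonzero, unital, pure \ca{} admits a unital embedding of~$\calZ$.
\end{thmIntro}

Theorems~\ref{B} and~\ref{C} need no assumption on ideals, exactness or quasitraces.

Section~\ref{sec:Rel} collects basic facts. In Section~\ref{sec:Single} we prove Theorem~\ref{A}, by finding a nonzero $\calZ$-stable hereditary subalgebra in every nonzero quotient. Two ideas there come from work on the generator problem: storing several elements in one matrix \cite{OZ}, and using commuting subalgebras to lower the number of generators \cite{GP, TW14}. Section~\ref{sec:TypeI} proves Theorem~\ref{B}. It combines the order zero factorizations of relative commutants from \cite{RT} and the dimension reduction of \cite{APTV} with an orthogonalization lemma for pure \ca s. Related results are pureness of $C(X,A)$ for certain pure $A$ \cite{SV}, and the equivalence of pure and strong pure infiniteness \cite{OAIc}. Theorem~\ref{C} is proved in Section~\ref{sec:Embed}.

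\section{Relative central sequence algebras}\label{sec:Rel}

In this section, we fix notation and record the results that we take from the literature. We use the $\varepsilon$-test \cite[Lemma~A.1]{Kir06} freely: countably many norm conditions on bounded variables have a solution in $A_\U$ if every finite subfamily has approximate solutions.

For a separable subset $S\subseteq A_\U$, we write $F(S,A):=F(C^*(S),A)$. This algebra is unital, its unit being the class of any element that acts as a unit on $C^*(S)$. We regard the zero algebra as unital, pure and without characters. For $a\in A_+$, set $\her(a):=\overline{aAa}$. We write $a\lhd e$ if $e$ is a positive contraction with $ea=a$. Given a strongly self-absorbing \ca{} $\calD$, we say that $A$ is \emph{separably $\calD$-stable} if each separable subset lies in a separable, $\calD$-stable subalgebra.

\begin{dfn}
Let $D$ be a unital, separable \ca. A separable subset $S\subseteq A_\U$ is \emph{$D$-central} (in $A$) if there is a unital \stHom{} $D\to F(S,A)$. We let $X_D(A)$ be the set of $x\in A$ such that $\{x\}$ is $D$-central. We say that $A$ has \emph{property $P_k(D)$} if every set of at most $k$ self-adjoint elements of $A$ is $D$-central.
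\end{dfn}

\begin{lma}\label{lma:Basic}
Let $D$ be a unital, separable \ca.
\begin{enumerate}[{\rm (1)}]
\item If $S$ is $D$-central, then so is every subset of $C^*(S)$.
\item If $\pi\colon A\to A_1$ is a \stHom, then $\pi(X_D(A))\subseteq X_D(A_1)$.
\item If $H\subseteq A$ is hereditary and $S\subseteq H$ is separable, then $F(S,H)\cong F(S,A)$.
\item A separable subalgebra $B\subseteq A$ is $D$-central if each of its finite subsets is arbitrarily close to $D$-central subalgebras of $A$. In particular, $X_D(A)$ is closed.
\item If $A$ has $P_k(D)$, then every set of at most $k$ self-adjoint elements of $A_\U$ is $D$-central.
\end{enumerate}
\end{lma}
\begin{proof}
Inclusions of commutants, and the map $\pi_\U$, induce unital \stHom s between the corrected algebras. This gives (1) and~(2). For~(3), choose a positive contraction $e\in H_\U$ that is a unit for $C^*(S)$. Then $y\mapsto eye$ induces the inverse of the natural map $F(S,H)\to F(S,A)$.

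Fix a countable, dense, unital $\mathbb Q[i]$-$\ast$-subalgebra $D_0\subseteq D$. A countable set of self-adjoint elements $t_j$ is $D$-central if and only if there are $y_d\in A_\U$ with $\|y_d\|\leq\|d\|$, for $d\in D_0$, such that
\[
[y_d,t_j]=(y_1-1)t_j=(y_{d^*}-y_d^*)t_j=(y_{\lambda dd'+d''}-\lambda y_dy_{d'}-y_{d''})t_j=0
\]
for all $j$, all $d,d',d''\in D_0$ and all $\lambda\in\mathbb Q[i]$. Hence (4) follows from the $\varepsilon$-test. For~(5), enumerate these relations and represent each $t_j$ by a self-adjoint sequence $(t_{j,n})_n$. By assumption, there are $y_{d,n}\in A$ with $\|y_{d,n}\|\le\|d\|$ that satisfy the first $n$ relations for the $t_{j,n}$ up to $1/n$. The classes of $(y_{d,n})_n$ satisfy all of them for the $t_j$.
\end{proof}

The dimension-drop algebra $Z_{2,3}\subseteq\calZ$ is finitely generated and contains two orthogonal, full, positive elements \cite[Proposition~5.1]{RW}. Dimension-drop algebras are semiprojective \cite{ELP}. We write $D^{\otimes n}$ for maximal tensor powers. Numbered references to \cite{PTV} are to its arXiv version of December 2025.

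\begin{thm}\label{thm:Known}
The following statements hold.
\begin{enumerate}[{\rm (1)}]
\item Every unital, pure \ca{} admits a unital \stHom{} from $Z_{2,3}$.
\item Let $A$ be separable. If $Z_{2,3}$ maps unitally to $F(A)$, then $A$ is $\calZ$-stable. If a strongly self-absorbing $\calD$ maps unitally to $F(A)$, then $A$ is $\calD$-stable.
\item There are finitely generated, unital \ca s $D_1,D_2,\ldots$ without characters such that every unital \ca{} without characters admits a unital \stHom{} from some $D_m$.
\item If $D$ is unital, separable and without characters, then $Z_{2,3}$ maps unitally to $D^{\otimes n}$ for some $n$.
\end{enumerate}
\end{thm}
\begin{proof}
Statement~(1) is due to Ng and Robert; see \cite[Corollary~3.3]{PTV}. For~(2), see Theorem~2.2 and the proof of Theorem~3.6 in \cite{PTV}. Statement~(3) is \cite[Proposition~3.3]{KR15}. For~(4), note that $D$ maps unitally to $F(D^{\otimes\infty})$, which therefore has no characters. By the criterion of \cite{OAIa} stated in the introduction, $D^{\otimes\infty}$ is $\calZ$-stable. Now use that $Z_{2,3}$ is semiprojective.
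\end{proof}

\section{The commutant of a single element}\label{sec:Single}

In this section, we prove Theorem~\ref{A}. The first two results show that, on a sufficiently small hereditary subalgebra, any fixed number of elements can be stored in a small perturbation of a given element.

\begin{lma}\label{lma:Local}
Let $A$ be a nonzero \ca, and let $V\subseteq A$ be open and nonempty. Then there is a nonzero hereditary subalgebra $H\subseteq A$ such that, for every positive $h\in H$ and every self-adjoint $y\in H$, some $x\in V$ satisfies $h,y\in C^*(x)$.
\end{lma}
\begin{proof}
Pick $a+ib\in V$ with $a,b$ self-adjoint and $a\neq0$. Replacing $V$ by $-V$ if necessary, we may assume that the maximum $\lambda$ of the spectrum of $a$ is positive. Choose $\delta\in(0,\lambda)$ such that $V$ contains the closed ball of radius $5\delta$ around $a+ib$. Set
\[
\mu:=\lambda-\delta,\qquad a_0:=\min(a,\mu),\qquad H_0:=\her((a-\mu)_+)\neq0.
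\]
The element $\mu-a_0$ is positive and orthogonal to $H_0$, so
\begin{equation}\label{eq:Top}
(a_0+w-\mu)_+=w\qquad\text{for all }w\in(H_0)_+.
\end{equation}

Let $\beta$ be the least real number such that $zbz\leq\beta z^2$ for all $z\in(H_0)_+$. For some such $z$, the element $d:=(z(b-\beta+\delta)z)_+$ is nonzero. Then $v:=zd\in H_0$ is nonzero, and $v^*(b-\beta+\delta)v=d^3\geq0$. Consequently,
\[
-\delta g^2\leq g(b-\beta)g\leq0\qquad\text{for all }g\in\her(vv^*)_+.
\]
Choose nonzero positive elements $f_0\lhd f\lhd g$ in $\her(vv^*)$. Set $H:=\her(f_0)$ and $b_0:=b-g(b-\beta)g$. Then $\|b-b_0\|\leq\delta$ and $fb_0f=\beta f^2$.

Let $h,y\in H$ be as in the statement. We may assume that they are contractions. Then
\[
x:=\big(a_0+\delta(f+h)\big)+i\big(b_0+\delta y\big)
\]
belongs to $V$, and $f+h\in C^*(x)$ by \eqref{eq:Top}. Since $h\lhd f$, we have $h=(f+h-1)_+$, and so $h,f\in C^*(x)$. Finally, $f(b_0+\delta y)f=\beta f^2+\delta y$ shows that $y\in C^*(x)$.
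\end{proof}

\begin{prp}\label{prp:Many}
Let $A$ be a nonzero \ca, and let $D$ be unital, separable and without characters. Assume that $X_D(A)$ has nonempty interior. Then, for each $k\geq2$, some nonzero hereditary subalgebra of $A$ has $P_k(D)$.
\end{prp}
\begin{proof}
Let $H$ be given by Lemma~\ref{lma:Local} for the interior of $X_D(A)$. Then $\{h,y\}$ is $D$-central whenever $h\in H$ is positive and $y\in H$ is self-adjoint.

If $\her(h)$ were commutative for some nonzero $h\in H_+$, then $D$ would map unitally to the nonzero commutative algebra $F(h,\her(h))$, which is impossible. Thus $H$ is not of type~I, and so it has an irreducible representation of dimension at least $k$. By Glimm's lemma \cite[Proposition~3.10]{RR}, there is a nonzero \stHom{} $C_0((0,1],M_k)\to H$. The hereditary subalgebra generated by its image has the form $H_1\otimes M_k$. Choose nonzero positive elements $e_0\lhd e$ in $H_1$. We show that $\her(e_0)\otimes e_{11}$ has $P_k(D)$.

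Let $t_1,\ldots,t_k\in\her(e_0)$ be self-adjoint. With $\Delta:=\sum_j je_{jj}$ and $S:=\sum_je_{j+1,j}$, set
\[
h:=e\otimes\Delta,\qquad y:=e\otimes(S+S^*)+\sum_jt_j\otimes e_{jj}.
\]
Then $[h,y]=e^2\otimes(S-S^*)$. For each $s\in(0,1]$, the pair $(s\Delta,s^2(S-S^*))$ generates $M_k$, and different values of $s$ give unitarily inequivalent pairs. By the Stone--Weierstrass theorem for type~I algebras \cite[11.1.6]{Dix}, these two functions of $s$ generate $C_0((0,1],M_k)$. Hence $C^*(h,y)$ contains $e\otimes M_k$. It therefore contains $\sum_jt_j\otimes e_{jj}$, and then each $t_j\otimes e_{11}$. The claim follows from parts (1) and~(3) of Lemma~\ref{lma:Basic}.
\end{proof}

The hereditary subalgebra shrinks as $k$ grows, but $D$ stays fixed. We next show that one large value of $k$ is enough.

\begin{lma}\label{lma:Tensor}
Let $D$ be a unital \ca{} generated by $r$ self-adjoint elements. Then $P_{k+nr}(D)$ implies $P_k(D^{\otimes n})$.
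\end{lma}
\begin{proof}
Let $H$ have $P_{k+nr}(D)$, and let $S\subseteq H$ consist of at most $k$ self-adjoint elements. Suppose that $\theta\colon D^{\otimes j}\to F(S,H)$ is a unital \stHom, where $0\leq j<n$. Lift the images of the $jr$ generators to a set $T$ of self-adjoint elements of $S'\cap H_\U$. By Lemma~\ref{lma:Basic}(5), there are unital \stHom s
\[
D\to F(S\cup T,H)\to F(S,H).
\]
The image of their composition commutes with that of $\theta$. Thus $D^{\otimes(j+1)}$ maps unitally to $F(S,H)$, and the result follows by induction.
\end{proof}

\begin{lma}\label{lma:Compress}
There is $k_0\in\mathbb N$ with the following property. If $H$ has $P_{k_0}(Z_{2,3})$, then every finite subset of $H_\U$ lies in a subalgebra generated by $k_0$ self-adjoint elements.

If moreover $H$ is separable and has $P_{k_0}(D)$, then $D$ maps unitally to $F(H)$.
\end{lma}
\begin{proof}
Let $d_1,\ldots,d_r$ be self-adjoint generators of $Z_{2,3}$, let $p,q\in Z_{2,3}$ be orthogonal, full and positive, and set $k_0:=2r+2$. Let $B\subseteq H_\U$ be generated by self-adjoint elements $t_1,\ldots,t_{k_0}$. We show that $B$ lies in a subalgebra generated by $k_0-1$ self-adjoint elements. The first statement then follows by adjoining one self-adjoint element at a time.

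By Lemma~\ref{lma:Basic}(5), there is a unital \stHom{} $\theta\colon Z_{2,3}\to F(B,H)$. Lift $\theta(d_i)$ to a self-adjoint $y_i\in B'\cap H_\U$. Multiplication by lifts defines a \stHom{} $\mu\colon B\otimes Z_{2,3}\to H_\U$ with $\mu(b\otimes1)=b$ and $\mu(b\otimes d_i)=by_i$. Let $C$ be generated by the $2r+1$ self-adjoint elements
\[
y_1,\ldots,y_r,\qquad \mu(t_{2j-1}\otimes p+t_{2j}\otimes q)\quad(j=1,\ldots,r+1).
\]
The closed subspace $\mu^{-1}(C)$ is a bimodule over $1\otimes Z_{2,3}$. It therefore contains $t_{2j-1}\otimes p^2$ and $t_{2j}\otimes q^2$. As $p$ and $q$ are full, it contains every $t_j\otimes1$. Thus $B\subseteq C$.

The second statement follows from the first by parts (5), (1) and~(4) of Lemma~\ref{lma:Basic}.
\end{proof}

\begin{prp}\label{prp:Interior}
Let $A$ be a \ca, and let $D$ be a unital, separable \ca{} such that $X_D(A)$ has nonempty interior.
\begin{enumerate}[{\rm (1)}]
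\item If $D$ is finitely generated and has no characters, then $A$ is separably $\calZ$-stable.
\item If $D$ is strongly self-absorbing, then $A$ is separably $D$-stable.
\end{enumerate}
\end{prp}
\begin{proof}
Set $\calD:=\calZ$ in case~(1), and $\calD:=D$ in case~(2).

\textbf{Claim:} \emph{If $A$ is separable and nonzero, then it has a nonzero $\calD$-stable ideal.}

In case~(1), let $D$ have $r$ self-adjoint generators, and use Theorem~\ref{thm:Known}(4) to choose $n$ such that $Z_{2,3}$ maps unitally to $D^{\otimes n}$. (For $D=Z_{2,3}$, simply take $n=1$.) Proposition~\ref{prp:Many} gives a nonzero hereditary subalgebra $H$ with $P_{k_0+nr}(D)$. By Lemma~\ref{lma:Tensor}, it has $P_{k_0}(Z_{2,3})$. Hence $Z_{2,3}$ maps unitally to $F(H)$ by Lemma~\ref{lma:Compress}.

In case~(2), Proposition~\ref{prp:Many} gives a nonzero hereditary subalgebra $H$ with $P_{k_0}(D)$. Since $D$ is $\calZ$-stable \cite{Win11}, the algebra $H$ also has $P_{k_0}(Z_{2,3})$. Hence $D$ maps unitally to $F(H)$ by Lemma~\ref{lma:Compress}.

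In both cases, $H$ is $\calD$-stable by Theorem~\ref{thm:Known}(2). Among separable \ca s, $\calD$-stability is preserved by stable isomorphism, inductive limits and extensions \cite[Sections~3 and~4]{TW07}. In particular, the ideal generated by $H$ is $\calD$-stable, which proves the claim.

Now let $A$ be separable. By permanence under inductive limits, $A$ has a maximal $\calD$-stable ideal $I$. The quotient map is open, so $X_D(A/I)$ has nonempty interior by Lemma~\ref{lma:Basic}(2). If $I\neq A$, then the claim and permanence under extensions contradict maximality. Thus $A$ is $\calD$-stable.

For general $A$, let $V\subseteq X_D(A)$ be open and nonempty, and let $A_1\subseteq A$ be any separable subalgebra that meets $V$. Choose separable subalgebras $A_1\subseteq A_2\subseteq\ldots$ such that a countable dense subset of $V\cap A_j$ lies in $X_D(A_{j+1})$. To do so, adjoin representing sequences for the elements $y_d$ in the proof of Lemma~\ref{lma:Basic}. For $B:=\overline{\bigcup_jA_j}$, the closed set $X_D(B)$ contains $V\cap B$. Hence $B$ is $\calD$-stable.
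\end{proof}

\begin{thm}\label{thm:Main}
For a \ca{} $A$, the following are equivalent:
\begin{enumerate}[{\rm (1)}]
\item $A$ is separably $\calZ$-stable.
\item $C^*(x)'\cap A_\U$ is pure for every $x\in A$.
\item The set of $x\in A$ for which $F(x,A)$ is pure is somewhere dense.
\item The set of $x\in A$ for which $F(x,A)$ has no characters is nonmeagre.
\end{enumerate}
If these conditions fail, then $F(x,A)$ has a character for a dense $G_\delta$-set of $x\in A$.
\end{thm}
\begin{proof}
The implication `(1)$\Rightarrow$(2)' is contained in \cite[Theorem~3.8]{PTV}. Quotients of pure \ca s are pure, and $\mathbb C$ is not. Thus (2) implies both (3) and~(4).

(3)$\Rightarrow$(1): By Theorem~\ref{thm:Known}(1), the set in~(3) lies in the closed set $X_{Z_{2,3}}(A)$, which therefore has nonempty interior. Apply Proposition~\ref{prp:Interior}(1).

(4)$\Rightarrow$(1): By Theorem~\ref{thm:Known}(3), the set in~(4) is the union of the closed sets $X_{D_m}(A)$. One of them has nonempty interior, and Proposition~\ref{prp:Interior}(1) applies again.

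If (1) fails, then each $X_{D_m}(A)$ is closed and nowhere dense. The last statement follows from Baire's theorem.
\end{proof}

\begin{thm}\label{thm:D}
Let $\calD$ be strongly self-absorbing. If a \ca{} $A$ is separably $\calD$-stable, then $X_\calD(A)=A$. Otherwise, $X_\calD(A)$ is closed and nowhere dense.
\end{thm}
\begin{proof}
Combine \cite[Theorem~2.6]{PTV}, Lemma~\ref{lma:Basic}(4) and Proposition~\ref{prp:Interior}(2).
\end{proof}

\begin{rmk}\label{rmk:Dense}
By \cite[Theorem~7.17]{RR}, there are unital, simple, separable, nuclear, infinite-dimensional \ca s $B_n$ such that $A:=\bigotimes_nB_n$ is not $\calZ$-stable. If $x\in B_1\otimes\cdots\otimes B_n$, then $B_{n+1}$ maps unitally to $F(x,A)$. Thus $F(x,A)$ has no characters for a dense set of $x$.
\end{rmk}

\section{Commutants of type I subalgebras}\label{sec:TypeI}

In this section, we prove Theorem~\ref{B}. For $\alpha,\beta\in\Cu(A)$, write $\alpha<_s\beta$ if $(k+1)\alpha\leq k\beta$ for some $k$. Consider the following conditions, for a fixed integer $M\geq1$:
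\begin{enumerate}[(a)]
\item If $\alpha<_s\beta$, then $\alpha\leq M\beta$.
\item If $\alpha'\ll\alpha$ and $k\geq1$, there is $\zeta$ with $k\zeta\leq\alpha$ and $\alpha'\leq M(k+1)\zeta$.
\end{enumerate}
By definition, $A$ is pure if they hold for $M=1$. In fact, \emph{$A$ is pure if they hold for some $M$}. This follows from \cite[Proposition~4.3]{PTV} and \cite[Proposition~4.9, Theorem~5.7]{APTV}.

\begin{lma}\label{lma:Perm}
Pureness passes to matrix algebras, hereditary subalgebras, quotients, extensions, products and ultraproducts.
\end{lma}
\begin{proof}
The first two are clear, since the Cuntz semigroup of a hereditary subalgebra is an ideal of the ambient one. For quotients and extensions, see \cite{PTVext}. It remains to treat products. If $c\precsim(d-\delta)_+$, then $c$ is a limit of elements $r^*dr$ with $\|r\|^2\leq\|c\|/\delta$. Such subequivalences can therefore be assembled coordinatewise.

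Let $a=(a_i)_i$ and $b=(b_i)_i$ be positive matrices over the product, and let $\varepsilon>0$. If $[a]<_s[b]$, there is $\delta>0$ with $[(a_i-\varepsilon)_+]<_s[(b_i-\delta)_+]$ for all $i$, and hence $(a-\varepsilon)_+\precsim b$. Given $k$, choose positive contractions $z_i\in\her(a_i)$ with
\[
k[z_i]\leq[(a_i-\tfrac\varepsilon2)_+],\qquad[(a_i-\varepsilon)_+]\leq(k+1)[(z_i-\tfrac12)_+].
\]
Then $z=(z_i)_i$ satisfies $k[z]\leq[a]$ and $[(a-\varepsilon)_+]\leq(k+1)[z]$.
\end{proof}

For $a\in A$, let $O(a)$ be the open set of irreducible representations $\pi$ with $\pi(a)\neq0$. The function $\pi\mapsto\|\pi(a)\|$ is lower semicontinuous, and $\{\pi:\|\pi(a)\|\geq\delta\}$ is compact for $\delta>0$ \cite[3.3.2, 3.3.7]{Dix}. For positive $a$, each compact subset of $O(a)$ lies in $O((a-\varepsilon)_+)$ for some $\varepsilon>0$. We write $s(a)\in A^{**}$ for the support projection.

\begin{lma}\label{lma:Halve}
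Let $A$ be pure, let $a,b\in A_+$, and let $C\subseteq O(a)\cap O(b)$ be compact. Then there are $v_1,v_2\in\overline{aAb}$ with $v_1^*v_2=0$, $v_1^*v_1=v_2^*v_2$ and $C\subseteq O(v_1)$.

In particular, $\her(a)$ contains positive elements $k_1\lhd\bar k_1$ and $k_2\lhd\bar k_2$ with
\begin{equation}\label{eq:Halve}
\bar k_1\bar k_2=0,\qquad O(\bar k_1)=O(\bar k_2),\qquad C\subseteq O(k_1)=O(k_2).
\end{equation}
\end{lma}
\begin{proof}
By compactness, there are $c\in A_+$ and $m\geq1$ with $C\subseteq O(c)$, $[c]\leq m[a]$ and $[c]\leq m[b]$. Almost divisibility gives $\zeta\in\Cu(A)$ that is nonzero at every point of $C$ and satisfies $(2m+2)\zeta\leq[c]$. Then $2\zeta\leq[a]$ and $2\zeta\leq[b]$. Realizing a cut-down of $\zeta$ in $\her(b)$, we find $k\in\her(b)_+$ with $C\subseteq O(k)$ and $2[k]\leq[a]$.

Choose $\varepsilon>0$ with $C\subseteq O((k-\varepsilon)_+)$. There is a row $v=(v_1,v_2)$ with $v^*v=(k-\varepsilon)_+\otimes1_2$ and $vv^*\in\her(a)$. This proves the first statement. For the second, apply functional calculus to $v_1v_1^*$ and $v_2v_2^*$.
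\end{proof}

\begin{lma}\label{lma:Transversal}
Let $A$ be pure, let $a,b\in A_+$, and let $C\subseteq O(a)$ and $C'\subseteq O(b)$ be compact. Then there are $a'\in\her(a)_+$ and $b'\in\her(b)_+$ with
\[
C\subseteq O(a'),\qquad C'\subseteq O(b'),\qquad\|s(a')s(b')\|<1.
\]
\end{lma}
\begin{proof}
Call $(a,C)$ and $(b,C')$ \emph{transversal} if the conclusion holds. This relation is symmetric.

\emph{Step 1: Transversality is equivalent to the existence of $k\in\her(a)_+$ with}
\begin{equation}\label{eq:Avoid}
C\subseteq O(k),\qquad\pi(b)\notin\pi(\her(k))\quad\text{for all }\pi\in C'.
\end{equation}
Given $a'$ and $b'$, take $k:=a'$. Conversely, given $k$, choose $a'\lhd e$ in $\her(k)$ with $C\subseteq O(a')$. For $\pi\in C'$ we have $\pi(b(1-e)b)\neq0$. By compactness, there is $\eta>0$ such that $d:=(b(1-e-\eta)b)_+$ satisfies $C'\subseteq O(d)$. Set $b':=bd^2b$. Then $O(b')=O(d)$ and $s(b')es(b')\leq(1-\eta)s(b')$. Since $s(a')\leq e$, we get $\|s(a')s(b')\|<1$.

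\emph{Step 2: If $a\lhd e\in A$, then it suffices to prove transversality in the quotient by the ideal $I$ generated by $(1-e)b$.} Here $C$ and $C'$ are intersected with the spectrum of $A/I$.

Lift an element that satisfies \eqref{eq:Avoid} in $A/I$ to $k'\in\her(a)_+$. The compact set $C\setminus O(k')$ lies in $O(k'')$ for some positive $k''\in\her(a)\cap I$. Then $k:=k'+k''$ satisfies \eqref{eq:Avoid}. Indeed, if $\pi(I)=0$, this holds by the choice of $k'$. Otherwise $\pi(eb)\neq\pi(b)$, and so $\pi(b)\notin\pi(\her(a))$.

\emph{Step 3: The lemma holds if $C\subseteq O(b)$.}

Choose $b_0:=(b-\varepsilon)_+$ with $C\subseteq O(b_0)$. By Lemma~\ref{lma:Halve}, there are $k\lhd e$ in $\her(a)$ with $C\subseteq O(k)$ and $2[e]\leq[b_0]$. It suffices to show that $(k,C)$ and $(b,C')$ are transversal. By Step~2, we may assume that $eb=b$. Then $2[b]\leq[b_0]$, and in particular $O(b)=O(b_0)$.

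We now use a scaling element, as in \cite{BC}. Let $f$ be a function of $b$, vanishing near zero, with $b_0\lhd f$. There are $v_1,v_2$ with $v_i^*v_j=\delta_{ij}f$ and $v_iv_i^*\in\her(b_0)$. Then $w:=v_1+(1-f)^{1/2}$ is an isometry with $w^*v_2=0$. Hence $q:=1-ww^*$ is a projection in $\her(b)$ with $qv_2=v_2$, and so $O(q)=O(b)$.

It now suffices to show that $(q,C')$ and $(k,C)$ are transversal. By Step~2, applied to $q\lhd q$, we may assume that $qk=k$. Choose elements of $\her(k)$ as in \eqref{eq:Halve}. Then $k_1$ is orthogonal to $q-\bar k_1\in\her(q)_+$. If $\pi(q)=\pi(\bar k_1)$, then $\pi(\bar k_2)=\pi(q\bar k_2)=0$, whence $\pi(\bar k_1)=0$ and $\pi(q)=0$. Thus $O(q-\bar k_1)=O(q)$, as required.

\emph{Step 4: The general case.}

Choose elements of $\her(a)$ as in \eqref{eq:Halve}, and consider the Banach space $\Theta:=\overline{k_2Ak_1}$. For $\theta\in\Theta$, set
\[
k_\theta:=(1+\theta)k_1^2(1+\theta)^*\in\her(a).
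\]
Since $\theta^2=0$, we have $O(k_\theta)=O(k_1)\supseteq C$ and $(\bar k_2-\theta)k_\theta=0$. Suppose that $0\neq\pi(b)\in\pi(\her(k_\theta))$. Then $\pi((\bar k_2-\theta)b)=0$. Further, $\pi((1-\theta)b)$ is a nonzero element of $\pi(\overline{k_1A})$, and so $\pi(k_1b)=\pi(k_1(1-\theta)b)\neq0$.

Set $d:=bk_1^2b$ and $W_n:=\{\pi:\|\pi(d)\|\geq1/n\}$. By Step~1, it is enough to find $\theta$ that lies in all of the sets
\[
G_n:=\big\{\theta\in\Theta:W_n\subseteq O((\bar k_2-\theta)b)\big\}.
\]
These are open, since $W_n$ is compact. By Baire's theorem, it remains to show that they are dense.

Let $\theta_0\in\Theta$ and $\varepsilon>0$. Set
\[
x:=(\bar k_2-\theta_0)bd,\qquad Y:=\{\pi:\|\pi(x)\|\geq\varepsilon/(4n^2)\}.
\]
Both $Y$ and $W_n$ lie in $O(d)\subseteq O(k_2)$. By Step~3, the pairs $(xx^*,Y)$ and $(k_2,W_n)$ are transversal. By symmetry and Step~1, there is $k\in\her(k_2)_+$ with $W_n\subseteq O(k)$ and $\pi(xx^*)\notin\pi(\her(k))$ for all $\pi\in Y$.

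Lemma~\ref{lma:Halve} and functional calculus give a contraction $w\in\overline{kA(d-\frac1{2n})_+}$ with $\|\pi(w)\|=1$ on $W_n$. Then $\|\pi(wd^2)\|\geq1/(4n^2)$ on $W_n$. Set $\theta:=\theta_0+\varepsilon wbk_1^2\in\Theta$, so that
\[
(\bar k_2-\theta)bd=x-\varepsilon wd^2.
\]
If this vanished at some $\pi\in W_n$, then $\pi\in Y$ and $\pi(xx^*)\in\pi(\her(k))$, a contradiction. Hence $\theta\in G_n$, and $\|\theta-\theta_0\|\leq\varepsilon\|bk_1^2\|$.
\end{proof}

\begin{lma}\label{lma:Orth}
There is $L\in\mathbb N$ with the following property. Let $A$ be pure, let $a,b\in A_+$, and let $\alpha\ll[a]$ and $\beta\ll[b]$. Then there are $a'\in\her(a)_+$ and $b'\in\her(b)_+$ with
\[
\alpha\ll L[a'],\qquad\beta\ll L[b'],\qquad\|s(a')s(b')\|\leq\tfrac14.
\]
\end{lma}
\begin{proof}
We claim that there is $n\geq2$ such that, for all data as in the statement and every contraction $x\in A$, one can achieve
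\[
\alpha\ll n[a'],\qquad\beta\ll n[b'],\qquad\|s(a')xs(b')\|\leq1-\tfrac1n.
\]
Suppose instead that $(A_n,a_n,b_n,\alpha_n,\beta_n,x_n)$ is a counterexample for each $n$. Choose positive contractions $e_n\in\her(a_n)$ and $f_n\in\her(b_n)$ with $\alpha_n\ll[(e_n-\frac34)_+]$ and $\beta_n\ll[(f_n-\frac34)_+]$. We obtain elements $e,f,x$ of the pure algebra $Q:=\prod_\U A_n$.

Let $u$ be a unitary $2\times2$ matrix over the unitization of $Q$ with upper left entry $x$. Apply Lemma~\ref{lma:Transversal} in $M_2(Q)$ to $e\oplus0$ and $u(f\oplus0)u^*$, with the compact sets on which these have norm at least $\frac12$. After functional calculus, we get $g\lhd\bar g$ in $\her(e)$ and $l\lhd\bar l$ in $\her(f)$ such that $\|\bar gx\bar l\|<1$, and such that $(e-\frac12)_+$ and $(f-\frac12)_+$ lie in the ideals generated by $g$ and $l$, respectively.

Lift these to $g_n\lhd\bar g_n$ in $\her(e_n)$ and $l_n\lhd\bar l_n$ in $\her(f_n)$. There is $m$ such that, for $\U$-almost all $n$,
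\[
[(e_n-\tfrac34)_+]\leq m[g_n],\qquad[(f_n-\tfrac34)_+]\leq m[l_n],\qquad\|\bar g_nx_n\bar l_n\|\leq1-\tfrac1m.
\]
For such $n\geq m$, the elements $g_n$ and $l_n$ contradict our choice. This proves the claim.

Now suppose that $\|s(a)s(b)\|\leq\theta$ with $\theta>0$. Choose $a_0\lhd e$ in $\her(a)$ and $b_0\lhd f$ in $\her(b)$ with $\alpha\ll[a_0]$ and $\beta\ll[b_0]$. The claim, applied to $a_0$, $b_0$ and $x:=ef/\theta$, gives $\|s(a')s(b')\|\leq(1-\frac1n)\theta$. Since $\alpha\ll n[a']$ implies $\alpha\ll n\alpha'$ for some $\alpha'\ll[a']$, and likewise for $\beta$, this can be iterated. Starting with $\theta=1$, we obtain the lemma with $L:=n^r$, where $(1-\frac1n)^r\leq\frac14$.
\end{proof}

It is convenient to allow commutants of multipliers.

\begin{prp}\label{prp:SelfAdj}
Let $A$ be pure, and let $t\in M(A)$ be self-adjoint. Then $E:=\{t\}'\cap A_\U$ is pure.
\end{prp}
\begin{proof}
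We verify (a) and~(b). It suffices to consider classes of positive matrices over $E$. Replacing $A$ by matrix algebras over it, we may consider elements of $E$ itself.

Let $B\subseteq E$ be a separable subalgebra. For $m\geq1$ and $j\in\mathbb Z$, set $\varphi_{m,j}(s):=(1-|ms-j|)_+$. These functions sum to $1$, and only finitely many $\varphi_{m,j}(t)$ are nonzero. Let $m(n)\to\infty$ along $\U$ so slowly that $g_{n,j}:=\varphi_{m(n),j}(t)^{1/2}$ satisfies
\[
\lim_{n\to\U}\sum_j\|[g_{n,j},d_n]\|=0
\]
for representatives $(d_n)_n$ of a countable dense subset of $B$.

The algebra $P:=\ell^\infty(\mathbb Z,A)_\U$ is pure. For $i=0,1$, let $P_i\subseteq P$ be the hereditary subalgebra of classes of families $(z_{n,j})$ with $z_{n,j}\in\overline{g_{n,2j+i}Ag_{n,2j+i}}$. Define
\begin{align*}
\rho_i&\colon B\to P_i,&(d_n)_n&\mapsto(g_{n,2j+i}\,d_n\,g_{n,2j+i})_{n,j},\\
\sigma_i&\colon P_i\to E,&(z_{n,j})_{n,j}&\mapsto\Big(\sum\nolimits_jz_{n,j}\Big)_n.
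\end{align*}
The summands are orthogonal, and $t$ is within $1/m(n)$ of a scalar on each of them. Thus $\sigma_i$ is a \stHom{} into $E$. The maps $\rho_i$ are completely positive of order zero, so they preserve Cuntz subequivalence over $B$ \cite{WZ}. Further, $\sigma_0\rho_0+\sigma_1\rho_1$ is the inclusion of $B$.

For~(a), let $a,b\in E_+$ satisfy $[a]<_s[b]$, and choose $B$ so that this holds in $\Cu(B)$. Then $\rho_i(a)\precsim\rho_i(b)$, since $P_i$ is pure. Hence
\[
[a]\leq[\sigma_0\rho_0(b)]+[\sigma_1\rho_1(b)]\leq2[b].
\]

For~(b), let $a\in E_+$, $\varepsilon>0$ and $k\geq1$. Take $B:=C^*(a)$, and set $a_i:=\rho_i(a)$ and $\alpha_i:=[(a_i-\frac\varepsilon3)_+]$. Let $\gamma$ be the automorphism $(z_{n,j})\mapsto(z_{n,j+1})$ of $P$. Two applications of Lemma~\ref{lma:Orth} in $P$ give $b_i\in\her(a_i)_+$ with $\alpha_i\ll L^2[b_i]$ and
\[
\|s(b_0)s(b_1)\|\leq\tfrac14,\qquad\|s(\gamma(b_0))s(b_1)\|\leq\tfrac14.
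\]
Only neighbouring functions $\varphi_{m,j}$ overlap. So for contractions $u\in\her(b_0)$ and $v\in\her(b_1)$ we have
\[
\|\sigma_0(u)\sigma_1(v)\|\leq\|uv\|+\|\gamma(u)v\|\leq\tfrac12.
\]
Set $c_i:=\sigma_i(b_i)\in\her(a)$. Then $\|s(c_0)s(c_1)\|\leq\frac12$, and the row $r:=(c_0,c_1)$ satisfies $r^*r\geq\frac12(c_0^2\oplus c_1^2)$. Consequently, $[c_0]+[c_1]\leq[rr^*]\leq[a]$.

Since $P_i$ is almost divisible, there is $\zeta_i\in\Cu(P_i)$ with $k\zeta_i\leq[b_i]$ and $\alpha_i\leq L^2(k+1)\zeta_i$. Then $\zeta:=\sigma_0(\zeta_0)+\sigma_1(\zeta_1)$ satisfies
\[
k\zeta\leq[a],\qquad[(a-\varepsilon)_+]\leq\sigma_0(\alpha_0)+\sigma_1(\alpha_1)\leq L^2(k+1)\zeta.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:TypeI}
Let $A$ be a pure \ca, and let $N\subseteq A_\U$ be a separable subalgebra that is locally approximated by type~I subalgebras. Then $N'\cap A_\U$ is pure.
\end{thm}
\begin{proof}
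We use the following form of reindexing. Let $S\subseteq M(A)_\U$ be separable. Every separable subalgebra $B\subseteq(A_\U)_\U$ admits a \stHom{} to $A_\U$ that fixes $B\cap A_\U$ and preserves commutation with, and annihilation by, each element of $S$. Now let $E\subseteq A_\U$ be defined by such commutation and annihilation conditions. If $E$ lies in a pure subalgebra $P\subseteq(A_\U)_\U$ whose elements satisfy the same conditions, then $E$ is pure. Indeed, the witnesses for any instance of (a) or~(b) lie in a separable subalgebra of $P$, which can be mapped back to $E$.

Call a separable \ca{} $N$ \emph{tame} if $\varphi(N)'\cap A_\U$ is pure for every pure $A$ and every \stHom{} $\varphi\colon N\to M(A)$. Quotients of tame algebras are tame, so in the steps below we may assume that $N\subseteq M(A)$. Set $E:=N'\cap A_\U$.

\emph{Step 1: If $N$ is locally approximated by tame subalgebras, then it is tame.}
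Choose tame $N_n\subseteq N$ with $\operatorname{dist}(b,N_n)\to0$ for all $b\in N$. Reindex with $P:=\prod_\U(N_n'\cap A_\U)$.

\emph{Step 2: Separable commutative \ca s are tame.}
By Step~1, it suffices to consider commuting self-adjoint elements $t_1,\ldots,t_j\in M(A)$. By induction, $E_0:=\{t_1,\ldots,t_{j-1}\}'\cap A_\U$ is pure, and $t_j$ acts on it as a multiplier. Reindex with $P:=\{t_j\}'\cap(E_0)_\U$, which is pure by Proposition~\ref{prp:SelfAdj}.

\emph{Step 3: If $N$ has a tame, full, hereditary subalgebra $N_0$, then it is tame.}
The natural map $E\to(N_0'\cap A_\U)/(N_0^\perp\cap A_\U)$ has pure codomain. Its kernel is $N^\perp\cap A_\U$, which is hereditary in $A_\U$ and hence pure. By Lemma~\ref{lma:Perm}, it remains to prove surjectivity.

Set $X:=\overline{NN_0}$. Then $N$ has a contractive approximate unit of elements $u=\sum_ir_ir_i^*$ with $r_i\in X$. For $y\in N_0'\cap A_\U$, set $y_u:=\sum_ir_iyr_i^*$. Since $X^*X\subseteq N_0$, we have $y_ur=ury$ and $r^*y_u=yr^*u$ for $r\in X$. The $\varepsilon$-test gives $y'\in A_\U$ with $y'r=ry$ and $r^*y'=yr^*$ for all $r\in X$. Then $y'$ commutes with $XX^*$, hence with $N$, and $y'-y$ annihilates $N_0$.

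\emph{Step 4: If an ideal $I\subseteq N$ and the quotient $N/I$ are tame, then so is $N$.}
The algebra $A_1:=I^\perp\cap A_\U$ is hereditary in $A_\U$, hence pure. Let $y\in I'\cap A_\U$, and let $u$ run through an approximate unit of $I$. Then $[yu,b]=y[u,b]$ for $b\in N$. Taking the approximate unit to be quasicentral, the $\varepsilon$-test shows that $E$ surjects onto the pure algebra $(I'\cap A_\U)/A_1$.

The kernel is $N'\cap A_1$. Since $N/I$ acts on $A_1$ by multipliers, $P:=N'\cap(A_1)_\U$ is pure. By reindexing, the kernel is pure, and therefore so is $E$.

A separable type~I algebra has a countable composition series in which each successive quotient has a full, commutative, hereditary subalgebra. By Steps 1--4 and transfinite induction, it is tame. Thus the algebra $N$ in the statement is tame, by Step~1. Since $A_\U$ is pure, so is $P:=N'\cap(A_\U)_\U$, and reindexing finishes the proof.
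\end{proof}

\section{Embedding the Jiang--Su algebra}\label{sec:Embed}

In this section, we deduce Theorem~\ref{C}. Theorem~\ref{thm:TypeI} supplies commuting dimension-drop algebras in the ultrapower, and an intertwining argument brings $\calZ$ down to the algebra itself.

\begin{thm}\label{thm:Embed}
Every nonzero, unital, pure \ca{} $A$ admits a unital embedding of~$\calZ$.
\end{thm}
\begin{proof}
Let $N\subseteq A$ be a separable, subhomogeneous subalgebra containing the unit. Applying Theorems~\ref{thm:TypeI} and~\ref{thm:Known}(1) repeatedly, we find a sequence of unital \stHom s $Z_{2,3}\to N'\cap A_\U$ with commuting images. This is possible because $N$ and finitely many of these images generate a subhomogeneous algebra. By \cite[Theorem~1.1]{DT}, we obtain unital \stHom s
\begin{equation}\label{eq:Z}
\calZ\to Z_{2,3}^{\ot\infty}\to N'\cap A_\U.
\end{equation}

By \cite{JS}, the algebra $\calZ$ is the closure of an increasing union of unital dimension-drop algebras $Z_j$, and its two factor embeddings into $\calZ\otimes\calZ$ are approximately unitarily equivalent. After passing to a subsequence, there are increasing finite sets $G_j\subseteq Z_j$ with dense union in $\calZ$, and unitaries $u_j\in Z_j\otimes Z_j$, such that
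\[
\|u_j(1\otimes d)u_j^*-d\otimes1\|<2^{-j}\qquad(d\in G_j).
\]

We construct unital \stHom s $\varphi_j\colon Z_j\to A$. By semiprojectivity, each unital \stHom{} $Z_j\to A_\U$ is represented by unital \stHom s into $A$. Thus \eqref{eq:Z} for $N=\mathbb C1$ gives $\varphi_1$. Given $\varphi_j$, let $\theta$ be the map \eqref{eq:Z} for $N=\varphi_j(Z_j)$, and set $v:=(\varphi_j\times\theta)(u_j)$. Then $\|v\theta(d)v^*-\varphi_j(d)\|<2^{-j}$ for $d\in G_j$. Restricting $v\theta(\cdot)v^*$ to $Z_{j+1}$ and choosing a suitable coordinate of a lift, we get $\varphi_{j+1}$ with
\[
\|\varphi_{j+1}(d)-\varphi_j(d)\|<2^{-j}\qquad(d\in G_j).
\]
The maps $\varphi_j$ converge pointwise on $\bigcup_jZ_j$. Their limit extends to a unital \stHom{} $\calZ\to A$, which is injective since $\calZ$ is simple.
\end{proof}

In particular, if $F(B,A)$ is pure for one separable $B\subseteq A_\U$, then $\calZ$ maps unitally to it, with no assumption on other relative commutants.

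By Theorems~\ref{A} and~\ref{B}, a pure \ca{} that is not separably $\calZ$-stable contains singly generated subalgebras whose relative commutants are not pure, and none of these is of type~I. We have not determined whether such a subalgebra can be nuclear.

\begin{qst}
Let $A$ be a pure \ca, with no assumption on its quasitraces. Is $N'\cap A_\U$ pure for every separable, nuclear subalgebra $N\subseteq A$?
\end{qst}

\begin{thebibliography}{99}

\bibitem{AGKP} T.~Amrutam, D.~Gao, S.~Kunnawalkam Elayavalli, and G.~Patchell, \emph{Strict comparison in reduced group \ca s}, Invent. Math. (2025).

\bibitem{APT} R.~Antoine, F.~Perera, and H.~Thiel, \emph{Tensor products and regularity properties of Cuntz semigroups}, Mem. Amer. Math. Soc. \textbf{251} (2018).

\bibitem{APTV} R.~Antoine, F.~Perera, H.~Thiel, and E.~Vilalta, \emph{Pure \ca s}, arXiv:2406.11052.

\bibitem{BC} B.~Blackadar and J.~Cuntz, \emph{The structure of stable algebraically simple \ca s}, Amer. J. Math. \textbf{104} (1982).

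\bibitem{DT} M.~Dadarlat and A.~S. Toms, \emph{$\calZ$-stability and infinite tensor powers of \ca s}, Adv. Math. \textbf{220} (2009).

\bibitem{Dix} J.~Dixmier, \emph{\ca s}, North-Holland, 1977.

\bibitem{ELP} S.~Eilers, T.~A. Loring, and G.~K. Pedersen, \emph{Stability of anticommutation relations: an application of noncommutative CW complexes}, J. Reine Angew. Math. \textbf{499} (1998).

\bibitem{EHS} S.~Evington, S.~Hua, C.~Schafhauser, A.~Seth, A.~Tikuisis, and S.~White, \emph{Regular simple nuclear \ca s}, arXiv:2610.09390.

\bibitem{GP} L.~Ge and S.~Popa, \emph{On some decomposition properties for factors of type $\mathrm{II}_1$}, Duke Math. J. \textbf{94} (1998).

\bibitem{JS} X.~Jiang and H.~Su, \emph{On a simple unital projectionless \ca}, Amer. J. Math. \textbf{121} (1999).

\bibitem{Kir06} E.~Kirchberg, \emph{Central sequences in \ca s and strongly purely infinite algebras}, Operator Algebras: The Abel Symposium 2004, Springer, 2006.

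\bibitem{KR15} E.~Kirchberg and M.~R{\o}rdam, \emph{When central sequence \ca s have characters}, Internat. J. Math. \textbf{26} (2015); arXiv:1409.1395.

\bibitem{OZ} C.~L. Olsen and W.~R. Zame, \emph{Some \ca s with a single generator}, Trans. Amer. Math. Soc. \textbf{215} (1976).

\bibitem{OAIa} OpenAI, \emph{The Kirchberg--R{\o}rdam character criterion}, preprint, September 2026, \url{github.com/openai/math}.

\bibitem{OAIb} OpenAI, \emph{Cuntz comparison and Jiang--Su absorption}, preprint, September 2026, \url{github.com/openai/math}.

\bibitem{OAIc} OpenAI, \emph{Weak pure infiniteness and O-infinity absorption}, preprint, September 2026, \url{github.com/openai/math}.

\bibitem{PTV} F.~Perera, H.~Thiel, and E.~Vilalta, \emph{Centrally pure \ca s}, J. Funct. Anal. \textbf{291} (2026), 111578.

\bibitem{PTVext} F.~Perera, H.~Thiel, and E.~Vilalta, \emph{Extensions of pure \ca s}, Trans. Amer. Math. Soc., to appear.

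\bibitem{RR} L.~Robert and M.~R{\o}rdam, \emph{Divisibility properties for \ca s}, Proc. Lond. Math. Soc. \textbf{106} (2013).

\bibitem{RT} L.~Robert and A.~Tikuisis, \emph{Nuclear dimension and $\calZ$-stability of non-simple \ca s}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem{RW} M.~R{\o}rdam and W.~Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. \textbf{642} (2010).

\bibitem{SV} A.~Seth and E.~Vilalta, \emph{Continuous functions over a pure \ca}, arXiv:2602.14809.

\bibitem{TW14} H.~Thiel and W.~Winter, \emph{The generator problem for $\calZ$-stable \ca s}, Trans. Amer. Math. Soc. \textbf{366} (2014).

\bibitem{TW07} A.~S. Toms and W.~Winter, \emph{Strongly self-absorbing \ca s}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem{Win11} W.~Winter, \emph{Strongly self-absorbing \ca s are $\calZ$-stable}, J. Noncommut. Geom. \textbf{5} (2011).

\bibitem{Win12} W.~Winter, \emph{Nuclear dimension and $\calZ$-stability of pure \ca s}, Invent. Math. \textbf{187} (2012).

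\bibitem{WZ} W.~Winter and J.~Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. \textbf{2} (2009).

\end{thebibliography}

\end{document}
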